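\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}
\title{The Positive Mass Problem for Isolated Quotient Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\subsection{The Sign of the Mass of an ALE manifold}
An ALE manifold is a complete Riemannian manifold whose end approaches a
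flat cone $\R^n/\Gamma$, where $\Gamma\subset O(n)$ is finite and acts
freely on the unit sphere. When $\Gamma$ is trivial, nonnegative scalar
curvature forces the mass to be nonnegative; this is the positive mass
theorem of Schoen and Yau~\cite{SY} and Witten~\cite{W81}. Hawking and
Pope~\cite{HP} conjectured that in dimension four the same is true for every
$\Gamma$, and LeBrun~\cite{LeB} found counterexamples. This leaves the
problem of deciding \emph{for which ends} the theorem holds. Three kinds of
answer are known.

\paragraph{Positivity.}
Witten's argument needs a spinor which is constant at infinity.
Nakajima~\cite{Nak} and Dahl~\cite{Dahl} proved that the mass is nonnegative
if the manifold is spin and the induced spin structure on the cone has a
nonzero parallel spinor. In dimension four this requires $\Gamma$ to be
conjugate in $O(4)$ to a subgroup of $SU(2)$, and for groups of even order
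it can also restrict the spin structure.

\paragraph{Negativity.}
LeBrun's examples are scalar-flat K\"ahler metrics on the line bundles
$\sO(-k)\to\C P^1$, $k\ge3$. Calderbank and Singer~\cite{CS} and Lock and
Viaclovsky~\cite{LV} constructed scalar-flat K\"ahler metrics on the minimal
resolutions of all the singularities $\C^2/\Gamma$ with $\Gamma\subset U(2)$.
By the formula of Hein and LeBrun~\cite{HL}, their mass is negative unless
$\Gamma\subset SU(2)$. These manifolds are in general not spin. Cyclic and
binary dihedral subgroups of $SU(2)$ can be reached by reversing the
orientation of LeBrun's metrics and taking quotients. We know of no earlier
example of negative mass for the binary tetrahedral, octahedral or
icosahedral group.

\paragraph{Comparison.}
For four-manifolds with a torus action, Alaee, Khuri and Kunduri~\cite{AKK}
bound the mass from below in terms of a Ricci-flat model with conical
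singularities.

\subsection{The Scope and Main Results of the paper}
We solve the problem for spin four-manifolds and for toric four-manifolds,
and we solve it for arbitrary four-manifolds for all groups but one. Consider
ALE manifolds of nonnegative scalar curvature.
\begin{enumerate}
\item[(A)] \emph{The condition of Nakajima and Dahl is necessary.} Given a
 spin structure on the cone $\R^4/\Gamma$, the mass is nonnegative for all
 spin manifolds with this end if and only if the cone has a nonzero parallel
 spinor (Theorem~\ref{thm:spin}).
\item[(B)] \emph{Without the spin condition, positivity fails for every
 $\Gamma\subset O(4)$ of order at least three}, including the three
 exceptional subgroups of $SU(2)$ (Theorem~\ref{thm:all}).
\item[(C)] \emph{For simply connected toric four-manifolds, positivity holds
 if and only if $|\Gamma|\le2$.} For $|\Gamma|=2$ the mass vanishes only on
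 the Eguchi--Hanson space (Theorem~\ref{thm:toric}).
\item[(D)] \emph{In every dimension, positivity fails for all but finitely
 many groups}, if we allow a second ALE end (Theorem~\ref{thm:high}).
\end{enumerate}
The examples in (A) and (B) are simply connected, scalar-flat and have one
end. We do not decide the case $\Gamma=\{\pm1\}$ for four-manifolds which are
neither spin nor toric.

The idea is to start from a Ricci-flat space of mass zero and to find hidden
positive scalar curvature in it, which a conformal change turns into negative
mass. For a cyclic group this curvature sits in a cone angle. Such a cone
angle is available when the lattice of $\Gamma$ has a nonzero vector $v$ with
\begin{equation}\label{eq:diamond}
 |v_1|+|v_2|<1 .
\end{equation}
A parallel spinor exists exactly when no vector satisfying~\eqref{eq:diamond}
is compatible with the spin structure. The same inequality governs the
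positivity statement in (C).

\subsection{Overview}
Section~\ref{sec:analysis} collects the conformal changes and gluing
constructions that we use. In Section~\ref{sec:cyclic} we treat cyclic
groups, and in Section~\ref{sec:noncyclic} we reduce the other groups to
these and prove (A) and (B). Section~\ref{sec:toric} contains the proof of
(C). In Section~\ref{sec:high} we prove (D), and we end with comments on what
remains and on related work.

\section{Analysis on ALE orbifolds}\label{sec:analysis}

\begin{definition}
An \emph{ALE orbifold} with group $\Gamma$ is a complete connected Riemannian
orbifold $(X^n,g)$, $n\ge4$, with finitely many singular points and
integrable scalar curvature $s$. We require that, outside a compact set, $X$
be diffeomorphic to the exterior of a ball in $\R^n/\Gamma$, with
\[
 \partial^k(g_{ij}-\delta_{ij})=O(r^{-\tau-k})\quad(k\ge0),
 \qquad \tau>\tfrac{n-2}{2}.
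\]
Its \emph{mass} is
\[
 m(g)=\lim_{r\to\infty}\int_{S_r/\Gamma}
 (\partial_ig_{ij}-\partial_jg_{ii})\,\frac{x^j}{r}\,dA .
\]
\end{definition}
The mass does not depend on the chart~\cite{Bar}. Only its sign matters here,
so we omit the usual normalizing constant. Groups are considered up to
conjugacy in $O(n)$.

\subsection{Conformal changes}
\begin{notation}
We put $a=4(n-1)/(n-2)$ and
\[
 Q(u)=\int_X\big(a|\nabla u|^2+su^2\big),\qquad
 \lambda(g)=\inf\{Q(1+w): w\in C_c^\infty(X)\}.
\]
We call $g$ \emph{coercive} if $Q(w)\ge c\int|\nabla w|^2$ on $C_c^\infty(X)$
for some $c>0$.
\end{notation}
The next two lemmas are standard for trivial $\Gamma$. They are due to Schoen
and Yau~\cite{SY} and to Lohkamp~\cite{Loh}.

\begin{lemma}\label{lem:conformal}
Assume that $s$ has compact support.
\begin{enumerate}
\item[(i)] If $g$ is coercive, it is conformal to a scalar-flat ALE metric of
 mass $m(g)-\lambda(g)$.
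\item[(ii)] Assume that there are $c>0$ and a nonempty bounded open set $U$
 such that
 \begin{equation}\label{eq:positive}
  Q(u)\ge c\int_X|\nabla u|^2+c\int_Uu^2
 \end{equation}
 for all $u$ which are constant near infinity. Then $g$ is coercive and
 $\lambda(g)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By coercivity and the Sobolev inequality, the infimum $\lambda(g)$ is
attained at a unique $u=1+w$ with $w$ in the completion of $C_c^\infty$ for
the Dirichlet norm. It solves $-a\Delta u+su=0$. Since $|u|$ is also a
minimizer, $u\ge0$, and so $u>0$ by the strong maximum principle. Near
infinity $u$ is harmonic, hence $u=1+Ar^{2-n}+o(r^{2-n})$, with the
corresponding estimates for derivatives. Integration by parts gives
\[
 \lambda(g)=-4(n-1)A\,\vol(S^{n-1}/\Gamma).
\]
The metric $u^{4/(n-2)}g$ is scalar-flat, and its mass is
$m(g)+4(n-1)A\,\vol(S^{n-1}/\Gamma)$.

(ii) Coercivity is immediate. If $Q(1+w_k)\to0$, then $\nabla w_k\to0$ in
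$L^2$, so $w_k\to0$ in $L^2(U)$ by the Sobolev inequality. This
contradicts~\eqref{eq:positive}.
\end{proof}

\begin{lemma}\label{lem:flat}
If $s\ge0$ and $m(g)<0$, then $X$ has a metric which is the flat cone metric
outside a compact set, and whose scalar curvature is nonnegative and
somewhere positive.
\end{lemma}
\begin{proof}
Use a radial cutoff on $A_R=\{R\le r\le2R\}$ to pass from $g$ to the flat
metric, and call the result $g_R$. Its mass is zero. On $A_R$ its scalar
curvature is $O(R^{-\tau-2})$, and it differs by $O(R^{-2\tau-2})$ from the
divergence of the mass integrand. Hence $\int_{A_R}s=-m(g)+o(1)$. Hardy's
inequality on the end gives $\int_{A_R}w^2\le CR^2\int|\nabla w|^2$ for
$w\in C_c^\infty$, and therefore
\[
 \Big|\int_{A_R}sw^2\Big|\le CR^{-\tau}\|\nabla w\|_2^2,\qquad
 \Big|\int_{A_R}sw\Big|\le CR^{\frac{n-2}{2}-\tau}\|\nabla w\|_2 .
\]
Since $s\ge0$ elsewhere, for large $R$ the metric $g_R$ is coercive and
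$\lambda(g_R)>0$.

The function $u$ of Lemma~\ref{lem:conformal} is then harmonic for the flat
metric on $r\ge2R$, and $A<0$. Choose $R'>2R$ such that $u<1$ and
$\nabla u\ne0$ on $r\ge R'$. Let $\psi$ be a smooth nondecreasing concave
function which is the identity up to a value slightly larger than
$\max_{r=R'}u$ and is constant near $1$. Replace $u$ by $\psi(u)$ on
$r\ge R'$. There $\Delta\psi(u)=\psi''(u)|\nabla u|^2$ is nonpositive and
somewhere negative. This conformal factor gives the required metric.
\end{proof}

\subsection{Gluing}
\begin{lemma}\label{lem:insert}
Let $W_0$ be a compact connected Riemannian manifold with boundary whose
scalar curvature is nonnegative and somewhere positive, and let $A$ be a
collar of $\partial W_0$. There is $\eta>0$ with the following property.

Let $X$ be a scalar-flat ALE orbifold with $m\le0$, and let $\Omega\subset X$
be a compact domain. Suppose that a collar of $\partial\Omega$ in $\Omega$ is
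identified with $A$, in such a way that a constant multiple of the metric of
$X$ is $\eta$-close in $C^2$ to the metric of $W_0$. Then
$(X\setminus\Omega)\cup W_0$ has a scalar-flat ALE metric of negative mass.
\end{lemma}
\begin{proof}
The lowest Neumann eigenvalue of $-\frac a2\Delta+s$ on $W_0$ is positive,
and it stays positive for metrics which are close in $C^2$. Rescale $X$ and
interpolate between the two metrics on $A$. The resulting metric is
scalar-flat outside $W_0$ and is $C\eta$-close to the given one on $W_0$. For
small $\eta$ it satisfies~\eqref{eq:positive} with $U$ the interior of $W_0$.
Apply Lemma~\ref{lem:conformal}.
\end{proof}

Let $x\in X$ have local group $\Gamma_x$, and let $W$ be an ALE manifold with
group $\Gamma_x$. We write $X\#_xW$ for the space obtained by replacing a
small ball around $x$ with a large compact part of $W$.

\begin{proposition}\label{prop:glue}
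Let $X$ and $W$ be scalar-flat. Assume that either
\begin{enumerate}
\item[(i)] $m(X)\le0$ and $m(W)<0$, or
\item[(ii)] $m(X)<0$.
\end{enumerate}
Then $X\#_xW$ has a scalar-flat ALE metric of negative mass.
\end{proposition}
\begin{proof}
(i) Apply Lemma~\ref{lem:flat} to $W$, and let $W_0$ be a large ball in it.
Small balls around $x$ converge, after magnification, to a ball in the flat
cone. So Lemma~\ref{lem:insert} applies.

(ii) In normal coordinates at $x$ we have $g=\delta+O(r^2)$. Fix a small $t$.
Scale $W$ down so far that on $A=\{t\le r\le2t\}$ its metric is
$\delta+O(t^2)$ in the scale-invariant $C^2$ norm. Interpolate on $A$. The
scalar curvature of the new metric is bounded on $A$ independently of $t$,
and it vanishes elsewhere. Hardy's inequality on $X\setminus B_t(x)$ holds
with a constant independent of $t$, and it gives
$\int_Aw^2\le Ct^2\int|\nabla w|^2$ for $w\in C_c^\infty$. So for small $t$
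the metric is coercive and $\lambda\ge-Ct^n$. By Lemma~\ref{lem:conformal}
we obtain a scalar-flat metric of mass at most $m(X)+Ct^n<0$.
\end{proof}

\begin{remark}\label{rem:equivariant}
All these constructions are equivariant for torus actions which are linear in
the charts used, because the cutoffs are radial and $u$ is unique. If a spin
structure on the regular part of $X$ induces on the link of $x$ a spin
structure which extends over $W$, then it extends to the regular part of
$X\#_xW$. If $W$ and the underlying space of $X$ are simply connected, so is
the underlying space of $X\#_xW$, by van Kampen's theorem.
\end{remark}

\section{Negative Mass for Cyclic Groups}\label{sec:cyclic}

From here through Section~\ref{sec:toric} we take $n=4$.

\subsection{Lattices and spin structures}
Let $\Gamma$ be cyclic, acting diagonally on $\C^2$, and put
\[
 N=\{v\in\R^2:\ \mathrm{diag}(e^{2\pi iv_1},e^{2\pi iv_2})\in\Gamma\},
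 \qquad \|v\|=|v_1|+|v_2| .
\]
The lattice $N$ contains $\Z^2$ with index $|\Gamma|$. Since $\Gamma$ acts
freely on $S^3$, the basis vectors $e_1,e_2$ are primitive in $N$. The torus
$T=\R^2/2\pi N$ acts effectively on $\C^2/\Gamma$.

\begin{definition}
An ALE orbifold with group $\Gamma$ is \emph{toric} if $T$ acts on it
isometrically, and the action is the standard one in an ALE chart. A
\emph{rod} is an open edge of the orbit space. Its \emph{rod vector} is the
primitive vector of $N$, defined up to sign, which generates the stabilizer
over it. The two unbounded rods have vectors $e_1$ and $e_2$.
\end{definition}

In all our spaces the free orbits form the product of an open disc with $T$.
Spin structures on this product correspond to homomorphisms
$\epsilon:N\to\Z/2$. Here $\epsilon(v)=1$ means that spinors change sign,
relative to an invariant frame, around the orbit of $v$. In that case we call
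$v$ \emph{odd}. The spin structure extends over a rod exactly when the rod
vector is odd, and then it also extends over the smooth fixed points. Thus
the spin structures on $(\C^2\setminus0)/\Gamma$ are the homomorphisms with
$\epsilon(e_1)=\epsilon(e_2)=1$.

Relative to an invariant frame, the constant spinors on $\C^2$ have the
weights $\frac12(\pm1,\pm1)$. Hence the spin structure $\epsilon$ has a
nonzero parallel spinor if and only if, for one choice of sign,
\begin{equation}\label{eq:susy}
 v_1\pm v_2\in\Z\quad\text{and}\quad
 v_1\pm v_2\equiv\epsilon(v)\pmod 2\qquad\text{for all }v\in N .
\end{equation}

\begin{lemma}\label{lem:hollow}
If $\epsilon$ has no nonzero parallel spinor, there is a primitive odd vector
$v\in N$ with $\|v\|<1$.
\end{lemma}
\begin{proof}
Write vectors as $\alpha(e_1+e_2)+\beta(e_1-e_2)$, so that
$2\alpha=v_1+v_2$ and $2\beta=v_1-v_2$. Let $N_0=\ker\epsilon$. It contains
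$e_1\pm e_2$, and the odd vectors form the coset $-e_1+N_0$. The set
$\|v\|<1$ is the translate by $-e_1$ of the square $0<\alpha,\beta<1$.

Suppose that this set contains no odd vector. Then every element of $N_0$ has
$\alpha\in\Z$ or $\beta\in\Z$. A group is not the union of two proper
subgroups, so one of $\alpha,\beta$ is integral on all of $N_0$. This
is~\eqref{eq:susy}, which we have excluded. Finally, if an odd vector is a
multiple of a primitive vector, then the latter is odd too.
\end{proof}

\subsection{A Gibbons--Hawking metric with a cone angle}
\begin{proposition}\label{prop:cone}
Let $v\in N$ be primitive with $\|v\|<1$. There is a toric scalar-flat ALE
orbifold $X_v$ of negative mass, with group $\Gamma$ and rod vectors
$e_1,v,e_2$. Its underlying space is simply connected. Its only possible
singular points are the two fixed points, and their groups
\[
 N/(\Z e_1+\Z v),\qquad N/(\Z v+\Z e_2)
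\]
have order smaller than $|\Gamma|$.
\end{proposition}
\begin{proof}
Both coordinates of $v$ are nonzero, because $e_1$ and $e_2$ are primitive.
After changing the signs of $e_1$ and $e_2$ we may assume $v_1,v_2>0$. The
two groups have orders $v_2|\Gamma|$ and $v_1|\Gamma|$. Put
\[
 \kappa=\|v\|<1,\qquad m_1=v_2/\kappa,\qquad m_2=v_1/\kappa,
\]
and choose $z_1<z_2$ with $m_1z_1+m_2z_2=0$. Consider the Ricci-flat metric of
Gibbons and Hawking~\cite{GH},
\begin{gather*}
 g=V^{-1}(d\sigma+B\,d\phi)^2+V(d\rho^2+dz^2+\rho^2d\phi^2),\\
 V=\sum_i\frac{m_i}{2R_i},\qquad B=\sum_i\frac{m_i(z-z_i)}{2R_i},\qquad
 R_i^2=\rho^2+(z-z_i)^2 .
\end{gather*}
We let $(\sigma,\phi)$ range over $T$, with
$e_1=\partial_\phi+\frac12\partial_\sigma$ and
$e_2=\partial_\phi-\frac12\partial_\sigma$.

On each of the three intervals of the axis $\rho=0$ the function $B$ is
constant. The field $\partial_\phi-B\partial_\sigma$ vanishes there, and it
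rotates the normal plane with unit speed. These three fields are
\[
 e_1,\qquad m_2e_1+m_1e_2=v/\kappa,\qquad e_2 .
\]
So $g$ is smooth along the unbounded rods, and it has cone angle $2\pi\kappa$
along the sphere $\Sigma$ lying over $[z_1,z_2]$. The space retracts onto
$\Sigma$. Since $m_1+m_2=1$ and $V$ has no dipole term, $g$ differs from the
flat metric on $\C^2/\Gamma$ by $O(r^{-4})$. Its mass is zero.

Let $t$ be the distance to $\Sigma$. Near any point of $\Sigma$, including
the two poles, $g$ would lift to a smooth metric on a local chart if
$v/\kappa$ had period $2\pi$. In normal exponential coordinates we can
therefore write
\[
 g=dt^2+g_t,\qquad g_t=t^2(1+t^2\alpha)(\kappa\,d\theta+\omega)^2+h .
\]
Here $\theta$ is the angle of period $2\pi$ along the orbits of $v$, and
$\alpha,\omega,h$ are a function, a one-form and a metric on a chart of
$\Sigma$, all smooth in $t^2$. In particular, the level sets of $t$ have
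bounded scalar curvature $s(g_t)$ and mean curvature $H=t^{-1}+O(t)$.

Fix a smooth nondecreasing function $L_0$ which equals $\kappa$ on
$[0,\frac13]$ and $1$ on $[\frac23,\infty)$. For small $\delta$ put
$L(t)=L_0(t/\delta)$ and
\[
 g_\delta=L(t)^2dt^2+g_t .
\]
Near $t=0$ the normal part of $g_\delta$ is $\kappa^2(dt^2+t^2d\theta^2)$ to
leading order, and the displayed form of $g_t$ shows that $g_\delta$ is a
smooth orbifold metric. Its local groups are the ones in the statement. As
$g$ is scalar-flat, the Gauss and Riccati equations give
\[
 s(g_\delta)=(1-L^{-2})\,s(g_t)+2HL'L^{-3}.
\]
Thus $s(g_\delta)$ vanishes for $t\ge\delta$ and is at least $-C$ for
$t\le\delta$. It is at least $c\delta^{-2}$ on a shell
$U=\{t/\delta\in I\}$, where $I$ is a fixed interval on which $L_0'$ is
bounded away from zero. The Poincar\'e inequality on the normal discs gives
\[
 \int_{t\le\delta}u^2\le C\int_Uu^2+C\delta^2\int|\nabla u|^2 .
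\]
Hence
\[
 Q(u)\ge(a-C\delta^2)\int|\nabla u|^2+(c\delta^{-2}-C)\int_Uu^2 .
\]
For small $\delta$, Lemma~\ref{lem:conformal} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:cyclic}
Let $\Gamma$ be cyclic.
\begin{enumerate}
\item[(i)] Every spin structure on the cone extends over a simply connected
 toric scalar-flat ALE manifold. If the spin structure has no nonzero
 parallel spinor, the mass can be taken negative.
\item[(ii)] If $|\Gamma|\ge3$, there is a simply connected toric scalar-flat
 ALE manifold with group $\Gamma$ and negative mass.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) We use induction on $k=|\Gamma|$. Suppose first that~\eqref{eq:susy}
holds. After changing the sign of $e_2$ if necessary, it holds with the plus
sign, and $N$ is generated by $\Z^2$ and $(1/k,-1/k)$. The Gibbons--Hawking
metric with $k$ collinear centres of weight $1/k$ is smooth, simply connected
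and Ricci-flat. Its rod vectors $(1-j/k,\,j/k)$, $0\le j\le k$, are all odd,
so the spin structure extends over it. This case includes $k=1$.

Otherwise take $v$ from Lemma~\ref{lem:hollow}. The vectors $e_1,v,e_2$ are
odd, so the spin structure extends over the regular part of $X_v$. The groups
of the singular points of $X_v$ are smaller than $\Gamma$. By induction, the
spin structures on their links extend over simply connected toric scalar-flat
ALE manifolds. Insert these by Proposition~\ref{prop:glue}(ii) and
Remark~\ref{rem:equivariant}.

(ii) The link is an orientable three-manifold, so it has a spin structure. If
that has no parallel spinor, apply (i). If it has one, we may assume that $N$
is generated by $\Z^2$ and $v=(1/k,-1/k)$. Then $\|v\|=2/k<1$, and $X_v$ is
smooth.
\end{proof}

\section{Negative Mass for Non-cyclic Groups}\label{sec:noncyclic}

A finite subgroup of $O(4)$ acting freely on $S^3$ is conjugate to a subgroup
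of $U(2)$, see~\cite{Scott}. Let $\Gamma\subset U(2)$ be such a group, and
assume that it is not cyclic. Let $\bar\Gamma\subset SO(3)$ be the group it
induces on $\C P^1$, and let $\Z_k\subset\Gamma$ be the subgroup of scalars.
An abelian group acting freely is cyclic, so $\bar\Gamma$ is not cyclic. It
is dihedral, tetrahedral, octahedral or icosahedral. In particular $|\Gamma|$
is even, so $-1\in\Gamma$ and $k$ is even.

If $k=2$, then $\Gamma\subset SU(2)$. Indeed, $\bar\Gamma$ is generated by
elements of order $2$ or $3$. Each of these has as preimage a non-scalar
cyclic group of order $4$ or $6$ acting freely, and a generator of such a
group has eigenvalues $\zeta,\zeta^{-1}$.

\begin{proposition}\label{prop:k4}
If $k\ge4$, every spin structure on the cone extends over a simply connected
scalar-flat ALE manifold of negative mass.
\end{proposition}
\begin{proof}
LeBrun's scalar-flat ALE metric on $\sO(-k)$ is invariant under $U(2)$ and
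has negative mass~\cite{LeB}. Let $X=\sO(-k)/\bar\Gamma$. This orbifold has
group $\Gamma$ at infinity and retracts onto the sphere
$\Sigma=\C P^1/\bar\Gamma$. It has three cyclic singular points, all on
$\Sigma$, and $X\setminus\Sigma=(\C^2\setminus0)/\Gamma$.

We claim that the spin structure extends over the regular part of $\Sigma$.
This is a condition on a meridian of $\Sigma$, and it can be checked on a
covering to which the meridian lifts. Choose a point of $\C P^1$ whose
stabilizer in $\bar\Gamma$ has even order $d$. Its stabilizer $\Gamma_1$ in
$\Gamma$ is diagonalizable and has order $dk$. Pull the spin structure back
to $(\C^2\setminus0)/\Gamma_1$, and let $N$ be the lattice of $\Gamma_1$. The
meridian is an orbit of the primitive vector $v=(1/k,1/k)$. The index of
$\Z e_1+\Z v$ in $N$ is $d$, which is even. So the nonzero classes of $v$ and
$e_1$ in $N/2N$ coincide, and $v$ is odd. This proves the claim.

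Now resolve the three singular points by Theorem~\ref{thm:cyclic}(i) and
Proposition~\ref{prop:glue}(ii).
\end{proof}

It remains to treat $\Gamma\subset SU(2)$. Let $Y$ be the minimal resolution
of $\C^2/\Gamma$. It is simply connected, and its exceptional spheres $E_i$
are indexed by the vertices of a Dynkin diagram of type $D$ or $E$. For a
proper subset $J$ of the vertices, let $Y_J$ be the orbifold obtained by
contracting the spheres $E_i$, $i\in J$. Its singular points are the Kleinian
singularities given by the components of $J$. We use the following result.

\begin{theorem}[Kronheimer~\cite{Kr}; see also~\cite{CSl}]\label{thm:kr}
The orbifold $Y_J$ carries a hyper-K\"ahler ALE metric with $\tau=4$.
\end{theorem}
These are Kronheimer's quotients for parameters on the walls given by $J$.
They are Ricci-flat and have mass zero. The unique spin structure of $Y$
induces on the cone a spin structure $\mathfrak s_0$, which has parallel
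spinors.

\begin{proposition}\label{prop:su2}
Let $\Gamma\subset SU(2)$ be non-cyclic.
\begin{enumerate}
\item[(i)] There is a simply connected scalar-flat ALE manifold with group
 $\Gamma$ and negative mass.
\item[(ii)] Every spin structure $\mathfrak s\ne\mathfrak s_0$ on the cone
 extends over such a manifold.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $J$ consist of two adjacent vertices. Then $Y_J$ has one singular
point, with group $\Z_3$. Apply Theorem~\ref{thm:cyclic}(ii) and
Proposition~\ref{prop:glue}(i).

(ii) Regard $Y$ as a compact manifold with boundary $S^3/\Gamma$, and use
cohomology with coefficients in $\Z/2$. Write
$\mathfrak s=\mathfrak s_0+\xi$ with $0\ne\xi\in H^1(\partial Y)$. We have
the exact sequence
\[
 0\to H^1(\partial Y)\to H^2(Y,\partial Y)\cong H_2(Y)\to H^2(Y).
\]
So $\xi$ corresponds to a class $\sum_{i\in S}E_i$, where $S$ is nonempty and
every vertex has an even number of neighbours in $S$. No two vertices of $S$
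are adjacent, since otherwise the forest spanned by $S$ would have a vertex
of valence one. Thus $\bigcup_{i\in S}E_i$ is a smooth surface, and $\xi$
extends to a class on its complement which is nonzero on every meridian.
Twisting the spin structure of $Y$ by this class, we extend $\mathfrak s$ to
the complement.

Let $j$ be a vertex adjacent to a vertex of $S$. It has an even, nonzero
number of neighbours in $S$, and at most three neighbours in all. So it has
exactly two in $S$. The set $J=S\cup\{j\}$ therefore has one component of
type $A_3$, and its other components are of type $A_1$. The spin structure
$\mathfrak s$ extends to the regular part of $Y_J$.

On the link of the $A_3$ point this spin structure differs from the one
induced by $Y$. The lattice of that point is generated by $\Z^2$ and
$(\frac14,-\frac14)$, so~\eqref{eq:susy} can hold only with the plus sign. It
thus holds for only one spin structure, the one which extends over the
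minimal resolution. Hence ours has no parallel spinor. By
Theorem~\ref{thm:cyclic}(i) it extends over a manifold of negative mass,
which we insert by Proposition~\ref{prop:glue}(i). We then resolve the $A_1$
points by Theorem~\ref{thm:cyclic}(i) and Proposition~\ref{prop:glue}(ii).
\end{proof}

We can now state the answer in dimension four.

\begin{theorem}\label{thm:spin}
Let $\Gamma\subset O(4)$ be a finite group acting freely on $S^3$, and let
$\mathfrak s$ be a spin structure on $(\R^4\setminus0)/\Gamma$. The following
are equivalent:
\begin{enumerate}
\item[(a)] every spin ALE manifold with end $(\Gamma,\mathfrak s)$ and
 $s\ge0$ has nonnegative mass;
\item[(b)] $\mathfrak s$ has a nonzero parallel spinor.
\end{enumerate}
If they fail, there is a simply connected scalar-flat spin ALE manifold with
this end and with negative mass.
\end{theorem}
\begin{proof}
That (b) implies (a) is the theorem of Nakajima and Dahl~\cite{Nak,Dahl}. If
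(b) fails, the example is given by Theorem~\ref{thm:cyclic}(i),
Proposition~\ref{prop:k4} or Proposition~\ref{prop:su2}(ii).
\end{proof}

\begin{theorem}\label{thm:all}
Every finite group $\Gamma\subset O(4)$ which acts freely on $S^3$ and has
order at least three is the group at infinity of a simply connected
scalar-flat ALE manifold of negative mass.
\end{theorem}
\begin{proof}
Combine Theorem~\ref{thm:cyclic}(ii), Proposition~\ref{prop:k4} and
Proposition~\ref{prop:su2}(i).
\end{proof}

\section{A Positivity Result for Toric Manifolds}\label{sec:toric}

Let $M$ be a simply connected toric ALE four-manifold. We apply the
classification of Orlik and Raymond~\cite{OR} to the double of a large ball
in $M$. It shows that $M/T$ is homeomorphic to a closed half-plane and that
the action is free over the interior. The boundary is a finite chain of rods,
separated by corners which correspond to the fixed points.

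\begin{theorem}\label{thm:toric}
Let $M$ be a simply connected toric ALE four-manifold with $s\ge0$. If every
rod vector satisfies $\|v\|\ge1$, then $m\ge0$.

In particular $m\ge0$ whenever $|\Gamma|\le2$. If $|\Gamma|=2$ and $m=0$,
then $M$ is an Eguchi--Hanson space.
\end{theorem}
By Theorem~\ref{thm:cyclic}(ii), the bound $|\Gamma|\le2$ cannot be improved.
The proof follows Brill's method~\cite{Brill}. The additional step is to use,
at each point, the longer of the two Hopf fields $e_1\pm e_2$.

\subsection{Coordinates on the orbit space}
Assume in this subsection and the next that the metric is the flat cone
metric outside a compact set. Let $q$ be the quotient metric on $M/T$. Let
$G$ be the Gram matrix of the Killing fields $e_1,e_2$, and put
$D=\sqrt{\det G}$. Near infinity we have $q=dr_1^2+dr_2^2$ and
$G=\mathrm{diag}(r_1^2,r_2^2)$.

Both $q$ and $G$ extend smoothly by reflection across a rod, and across the
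two rods at a corner. So the double of $M/T$ is a Riemann surface
homeomorphic to the plane. Near infinity it has the holomorphic coordinate
$w=\frac12(r_1+ir_2)^2$, and hence it is isomorphic to $\C$. We obtain a
conformal coordinate $\zeta=z+i\rho$ which maps $M/T$ onto $\{\rho\ge0\}$. We
normalize it so that $\zeta=w+O(1/w)$; the Laurent coefficients are real.
Define
\begin{gather*}
 q=e^{2\nu}(d\rho^2+dz^2),\qquad D=\rho\,e^{Z},\\
 F=\max_\pm|e_1\pm e_2|^2=G_{11}+G_{22}+2|G_{12}|,\qquad
 \chi=\frac{G_{11}-G_{22}}{2F},\\
 E=Fe^{-Z},\qquad f=\nu-Z+\tfrac12\log F .
\end{gather*}
Away from the corners, $\nu$ and $Z$ are smooth up to the boundary, and
$F,\chi,E,f$ are locally Lipschitz.

At a corner $z_j$, the function $\zeta-z_j$ is the square of a conformal
coordinate on the reflected surface. With $\varepsilon=|\zeta-z_j|$ it
follows that $Z$, $\chi$ and $f$ are bounded, that $E=O(\varepsilon)$, and
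that the gradients of $\nu,Z,\chi,f$ are $O(1/\varepsilon)$.

\begin{lemma}\label{lem:axis}
On a rod with vector $v$, the function $\chi$ is constant and $f=\log\|v\|$.
\end{lemma}
\begin{proof}
On the rod, $G$ has rank one and kernel $v$. So $G_{11}:G_{22}:|G_{12}|$
equals $v_2^2:v_1^2:|v_1v_2|$, and $\chi$ is constant. For $K=e_1\pm e_2$ we
have
\[
 |K|^2|v|^2-\langle K,v\rangle^2=\det(K,v)^2D^2 .
\]
Near the rod, smoothness of the metric gives $|v|^2=e^{2\nu}\rho^2(1+o(1))$
and $\langle K,v\rangle=O(\rho^2)$. Therefore $|K|e^{\nu-Z}$ tends to
$|v_2\mp v_1|$. Take the maximum over the two signs.
\end{proof}

\subsection{The main inequality}
\begin{proposition}\label{prop:ineq}
Let the bounded rods have vectors $v^{(j)}$ and lengths $\ell_j$ in the
coordinate $z$. Then
\begin{equation}\label{eq:main}
 \frac12\int_{M/T}\rho\,s\,dA_q+\sum_j\ell_j\log\|v^{(j)}\|\le0 .
\end{equation}
\end{proposition}
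\begin{proof}
Let $K_q$ be the Gauss curvature of $q$. The formula for the scalar curvature
of a torus bundle gives
\[
 s\le2K_q-2\frac{\Delta_qD}{D}+|\nabla\log D|_q^2
   -\frac14\,q^{\alpha\beta}\,
    \tr(G^{-1}\partial_\alpha G\,G^{-1}\partial_\beta G).
\]
The omitted term is a negative multiple of the squared curvature of the
horizontal distribution.

Put $\varphi=\frac12\log F$. Where $\pm G_{12}>0$, use the basis
$e_1\pm e_2$, $\frac12(e_1\mp e_2)$, whose determinant has absolute value
one. In the dual basis $\theta_1,\theta_2$ we have
$G=F(\theta_1+\chi\theta_2)^2+D^2F^{-1}\theta_2^2$. So the trace term,
with its factor $\frac14$, equals
\[
 |\nabla\varphi|^2+|\nabla(\log D-\varphi)|^2+\frac{F^2}{2D^2}|\nabla\chi|^2 .
\]
This also holds almost everywhere on $\{G_{12}=0\}$, because $\nabla G_{12}$
vanishes almost everywhere on that set.

From now on derivatives and norms refer to $d\rho^2+dz^2$. We substitute
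$e^{2\nu}K_q=-\Delta\nu$ and $D=\rho e^Z$, and we use
\[
 |\nabla Z|^2-\nabla Z\cdot\nabla\varphi+|\nabla\varphi|^2
 =\tfrac34|\nabla Z|^2+\tfrac14|\nabla\log E|^2 .
\]
We obtain, almost everywhere,
\[
 \tfrac12\rho e^{2\nu}s\le
 -\mathrm{div}\big(\rho\nabla(\nu+Z)\big)+\partial_\rho f
 -\tfrac34\rho|\nabla Z|^2-\frac{\rho|\nabla E|^2}{4E^2}
 -\frac{E^2|\nabla\chi|^2}{4\rho}.
\]
The sum of the last two quotients is at least $\frac12|\nabla E||\nabla\chi|$.
Hence
\begin{equation}\label{eq:pointwise}
 \tfrac12\rho e^{2\nu}s\le
 -\mathrm{div}\big(\rho\nabla(\nu+Z)\big)+\partial_\rho f
 -\tfrac12|dE\wedge d\chi| .
\end{equation}

Integrate~\eqref{eq:pointwise} over the half-disc $|\zeta|\le R$ with
half-discs of radius $\varepsilon$ around the corners removed. We use Stokes'
theorem for Lipschitz functions, and for the last term the inequality
$\int|dE\wedge d\chi|\ge|\oint E\,d\chi|$. The small semicircles contribute
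$O(\varepsilon)$. On the axis, $\rho\nabla(\nu+Z)$ and $E\,d\chi$ vanish, and
by Lemma~\ref{lem:axis} the term $\partial_\rho f$ contributes
$-\sum_j\ell_j\log\|v^{(j)}\|+o(1)$. The unbounded rods do not appear, since
$\|e_1\|=\|e_2\|=1$.

On the large semicircle $\zeta=Re^{i\vartheta}$ we have
\[
 \nu+Z=-\tfrac12\log2R,\qquad f=0,\qquad \log E=\log 2R,\qquad
 \chi=\tfrac12\cos\vartheta,
\]
up to errors $O(R^{-2})$ with gradients $O(R^{-3})$. The divergence term
therefore contributes $R+O(R^{-1})$. The term $\partial_\rho f$ contributes
$O(R^{-1})$, and $\frac12|\oint E\,d\chi|=R+O(R^{-1})$. The leading terms
cancel. Letting $\varepsilon\to0$ and $R\to\infty$ gives~\eqref{eq:main}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:toric}}
Suppose that $m<0$. By Lemma~\ref{lem:flat} and Remark~\ref{rem:equivariant},
$M$ has a toric metric which is flat near infinity and whose scalar curvature
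is nonnegative and somewhere positive. If all rod vectors have $\|v\|\ge1$,
this contradicts~\eqref{eq:main}. For $|\Gamma|\le2$ the lattice $N$ is
contained in $\Z^2\cup(\Z+\frac12)^2$, so all its nonzero vectors have
$\|v\|\ge1$.

Now let $|\Gamma|=2$ and $m=0$. Suppose that $s\not\equiv0$. Choose an
invariant compactly supported function $s_0\not\equiv0$ with
$0\le s_0\le s$, and solve $-a\Delta u+s_0u=0$ with $u\to1$. As in
Lemma~\ref{lem:conformal}, the metric $u^2g$ has nonnegative scalar curvature
and smaller mass, which is impossible. So $s=0$.

For an invariant cutoff function $\psi\ge0$, the metrics $g-t\psi\,\Ric$ are
coercive for small $t$, and
\[
 \lambda(g-t\psi\,\Ric)=t\int\psi|\Ric|^2+O(t^2).
\]
By Lemma~\ref{lem:conformal} and the first part of the theorem, $\Ric=0$.
Yan~\cite{Yan} has proved that a Ricci-flat ALE four-manifold with
$|\Gamma|=2$ is an Eguchi--Hanson space. \qed

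\section{Higher Dimensions}\label{sec:high}

When $\Gamma$ is large, some region of the cone looks like a flat space with
short circles. We will replace such a region by a bubble of the type
introduced by Witten~\cite{W82} and by Brill and Horowitz~\cite{BH}.

\begin{lemma}\label{lem:bubble}
Let $T^k$ be a flat torus, with $k\ge1$, and let $d\ge2$. There is a
connected Riemannian manifold which agrees with $\R^d\times T^k$ outside a
compact set, and whose scalar curvature is nonnegative and somewhere
positive.
\end{lemma}
\begin{proof}
Choose a closed circle subgroup of $T^k$, of length $\ell$. Write the flat
metric as $dy^2+g'$, where $\partial_y$ is the unit field along this circle
and $g'$ is pulled back from the quotient torus. On
$(t_0,\infty)\times S^{d-1}\times T^k$ consider
\[
 \frac{dt^2}{h(t)}+h(t)\,dy^2+t^2g_{S^{d-1}}+g',\qquad h=1-\frac{p(t)}{t^{d-1}} .
\]
Its scalar curvature is
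\[
 -h''-\frac{2(d-1)h'}{t}+\frac{(d-1)(d-2)(1-h)}{t^2}=t^{1-d}p'' .
\]
The circle closes smoothly at $t_0$ if $h(t_0)=0$ and $h'(t_0)=4\pi/\ell$,
that is, if
\[
 p(t_0)=t_0^{d-1},\qquad
 p'(t_0)=-t_0^{d-1}\Big(\frac{4\pi}{\ell}-\frac{d-1}{t_0}\Big).
\]
For large $t_0$ this slope is negative. We can then choose $p$ smooth, convex
and nonincreasing, with these initial values and with $p=0$ for large $t$. We
have $h>0$ for $t>t_0$, and $p''>0$ somewhere.
\end{proof}

\begin{lemma}\label{lem:collapse}
Let $\Gamma_i\subset O(n)$ be finite groups acting freely on $S^{n-1}$, with
$|\Gamma_i|\to\infty$. After passing to a subsequence and choosing base
points, the cones $\R^n/\Gamma_i$ converge smoothly to $\R^{n-k}\times T^k$,
where $T^k$ is a flat torus and $1\le k\le n/2$.
\end{lemma}
\begin{proof}
The dimension $n=2l$ is even, and we may assume $\Gamma_i\subset U(l)$,
see~\cite{Wolf}. Let $A_i\subset\Gamma_i$ be generated by the elements at
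distance less than $\frac12$ from the identity in the operator norm. By the
standard proof of Jordan's theorem, $A_i$ is abelian and has bounded index.
After conjugation $A_i$ is diagonal. A subsequence of the $\Gamma_i$
converges in the Hausdorff metric to a compact group $\Gamma_\infty$, whose
identity component is diagonal.

The principal stabilizer of $\Gamma_\infty$ on $\C^l$ is trivial. Indeed, it
acts trivially on the normal space of a principal orbit. The orbits of a
diagonal torus are isotropic, so this normal space contains $\sqrt{-1}$ times
the tangent space. By complex linearity the stabilizer fixes the tangent
space too.

Choose $x$ with trivial stabilizer and with no vanishing coordinate. By
compactness there is $c>0$ such that, for large $i$, every
$\gamma\in\Gamma_i$ with $|\gamma x-x|<c$ lies in $A_i$. So a ball of fixed
radius around $x$ in $\R^n/\Gamma_i$ is isometric to a ball in
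\[
 \big(\R_+^l\times(\R^l/2\pi N_i),\ \textstyle\sum_j dr_j^2+r_j^2d\phi_j^2\big),
\]
where $N_i$ is the lattice of $A_i$. Since $|A_i|\to\infty$, the length
$\ell_i$ of a shortest nonzero vector of $2\pi N_i$, measured at $x$, tends
to zero.

Magnify by $1/\ell_i$; this only moves the base point along a ray of the
cone. The coefficients of the metric converge smoothly to constants. The
rescaled lattices have shortest vectors of length one, so a subsequence of
them converges to a discrete subgroup of $\R^l$ of some rank $k\ge1$.
\end{proof}

\begin{theorem}\label{thm:high}
For every $n\ge4$ there is a constant $C(n)$ with the following property. Let
$\Gamma\subset O(n)$ be a finite group acting freely on $S^{n-1}$, with
$|\Gamma|>C(n)$. Then there is a complete connected scalar-flat manifold with
two ALE ends, both with group $\Gamma$, one of which has negative mass.
\end{theorem}
\begin{proof}
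Otherwise there is a sequence of groups $\Gamma_i$, with
$|\Gamma_i|\to\infty$, for which no such manifold exists. Let
$\R^{n-k}\times T^k$ be the limit given by Lemma~\ref{lem:collapse}. Let
$W_0$ be a large compact part of the manifold of Lemma~\ref{lem:bubble}. For
large $i$, Lemma~\ref{lem:insert} applies to the flat orbifold
$\R^n/\Gamma_i$. It gives a scalar-flat ALE orbifold $(X,g)$ of negative mass
whose only singular point is the vertex. Near the vertex, $g$ is conformal to
the flat metric.

Let $\mathcal G$ be the Green's function of $g$ with pole at the vertex. For
$\varepsilon>0$, the metric $(1+\varepsilon\mathcal G)^{4/(n-2)}g$ is
scalar-flat and complete on the complement of the vertex. Inversion shows
that the vertex has become an ALE end with group $\Gamma_i$. The mass of the
original end has changed by $O(\varepsilon)$, so it is still negative for
small $\varepsilon$. This is a contradiction.
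\end{proof}

\subsection{Comments}
By Theorem~\ref{thm:all}, the only nontrivial group for which the conjecture
of Hawking and Pope can hold is $\{\pm1\}$. For this group it holds on spin
manifolds, because both spin structures on the cone have parallel spinors,
and on simply connected toric manifolds, by Theorem~\ref{thm:toric}. The
second class contains manifolds which are not spin, such as the connected
sums of $T^*S^2$ with copies of $\C P^2$ of either orientation. The general
case remains open. Our proof does not extend to it, since the choice between
the two Hopf fields uses the torus action.

In Theorem~\ref{thm:high} the constant $C(n)$ is not explicit. The second end
can be avoided whenever $\Gamma$ is the group of some one-ended scalar-flat
ALE manifold, by Proposition~\ref{prop:glue}(ii).

\subsection{Relationship to other Results}
The parallelogram~\eqref{eq:diamond} also occurs in the study of Ricci-flat
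toric ALE metrics. Andersson, Dahl and Nilsson~\cite{ADN} use the fact that
the bounded rods of such a metric, if it is not hyper-K\"ahler, have their
vectors inside it. Theorem~\ref{thm:toric} is a statement of a different kind
about the same parallelogram: negative mass needs at least one rod vector
inside it. It is close in spirit to the comparison theorem of~\cite{AKK}, but
its proof does not use a comparison metric.

In string theory, the vectors with $\|v\|<1$ label the localized tachyons of
the orbifold $\C^2/\Gamma$, and a parity condition on them is imposed by the
GSO projection~\cite{APS,MNP}. The principle that an orbifold without
supersymmetry has such an instability comes from these papers.
Lemma~\ref{lem:hollow} is an elementary form of it, and
Theorem~\ref{thm:spin} realizes the instability by smooth metrics of negative
mass. That a cone angle below $2\pi$ can be smoothed into positive scalar
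curvature is also well known; see Li and Mantoulidis~\cite{LM}. We gave a
direct argument because the singular surface passes through orbifold points.

\end{document}
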